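\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\be}{\mathbf{E}}
\newcommand{\bp}{\mathbf{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\leb}{\operatorname{Leb}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
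\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Burgers turbulence with power-law forcing]
{Burgers turbulence with power-law Gaussian forcing:\\ Kolmogorov spectrum and bifractal intermittency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper deals with the inviscid potential Burgers equation on the $d$-dimensional torus, driven by a Gaussian force which is white in time and whose potential has spatial regularity $H\in(\frac12,2)$. Set $h=\frac{2H-1}{3}$. We prove that the $p$-th moment of a velocity increment over a distance $r$ is, up to constants, $r^{ph}$ if $p<1/h$, $r\log(1/r)$ if $p=1/h$, and $r$ if $p>1/h$. We also find the algebraic tail of the increments. For $d=H=1$ this establishes the $k^{-5/3}$ spectrum and the bifractal scaling predicted by Chekhlov and Yakhot, and it rules out the multiscaling suggested by later simulations.
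\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The subject of this paper is the randomly forced Burgers equation on $\T^d=\R^d/\Z^d$,
\begin{equation}\label{e1}
\frac{\partial u}{\partial t}+(u\cdot\nabla)u=\nu\Delta u+\nabla\dot W,\qquad u=\nabla\phi,
\end{equation}
in the limit $\nu\downarrow0$. The initial potential $\phi_0$ is any continuous function. The Gaussian noise $\dot W$ is white in time and homogeneous in space, and its $k$-th Fourier mode has an amplitude of order $|k|^{-H-d/2}$, with $\frac12<H<2$. The force therefore acts on all scales, and for $H\le1$ it is only a distribution in space.

This model is of interest for several reasons.

\smallskip
\noindent$\bullet$ It has the advection term of the Navier--Stokes equation, and it is a standard test for theories of turbulence \cite{BK}. Power-law forces are the ones used in renormalization group treatments.

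\smallskip
\noindent$\bullet$ The potential $\phi$ solves the KPZ equation with a noise having long range correlations \cite{MHKZ}.

\smallskip
\noindent$\bullet$ The field $e^{-\phi/2\nu}$ solves a stochastic heat equation with multiplicative colored noise, of the kind studied in \cite{HHNT}. It is given by the Feynman--Kac formula
\begin{equation}\label{FK}
e^{-\phi(t,x)/2\nu}=\be_B\Big[\exp\Big(-\frac1{2\nu}\Big\{\phi_0(\ga_0)+\int_0^tW(ds,\ga_s)\Big\}\Big)\Big],\qquad \ga_s=x+\sqrt{2\nu}B_{t-s},
\end{equation}
where $B$ is an independent Brownian motion. The inviscid limit is thus the zero temperature limit of a directed polymer.

\smallskip
The small scales of the flow are described by the structure functions
\begin{equation}\label{Sp}
S_p(z)=\be\int_{\T^d}|u(t,x+z)-u(t,x)|^p\,dx,\qquad p>0,
\end{equation}
and by the exponents $\zeta_p=\lim_{z\to0}\log S_p(z)/\log|z|$. The flow is called \emph{intermittent} if $\zeta_p$ is not proportional to $p$. It is \emph{bifractal} if the graph of $\zeta_p$ consists of two straight pieces, and one speaks of \emph{multiscaling} if the graph is curved.

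The case of a force which is smooth in space is well understood. Stationary solutions were constructed in \cite{EKMS,IK}, and the inviscid limit is treated in \cite{EKMS,GIKP}. Boritchev \cite{Bo1,Bo2} obtained sharp bounds on the structure functions, with $\zeta_p=\min(p,1)$; see also \cite{BoK}. These bounds rest on an estimate of $\nabla u$ from above, which is not available for the rough forces considered here.

For power-law forces, dimensional analysis suggests that a typical increment over a distance $r$ has size $r^h$, where
\begin{equation}\label{defh}
h=\frac{2H-1}{3}\in(0,1).
\end{equation}
Chekhlov and Yakhot \cite{CY1,CY2} simulated the case $d=H=1$, in which $h$ takes Kolmogorov's value $\frac13$. They reported a $k^{-5/3}$ energy spectrum, exponents close to $\min(p/3,1)$, and a density of negative increments decaying with a power close to $4$. Multiscaling was then reported for a range of spectra by Hayot and Jayaprakash \cite{HJ}. Mitra, Bec, Pandit and Frisch \cite{MBPF} also saw multiscaling in inviscid simulations of very high resolution. They pointed out that a logarithmic correction can imitate it, and they judged bifractality to be likely. We refer to \cite{BK} for an account of this question, which as far as we know has remained open.

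The closest rigorous results known to us concern minimizing paths with prescribed end points. Dembin, Elboim and Peled \cite{DEP} found their fluctuation exponents in a fractional Brownian environment, and Otto, Palmieri and Wagner \cite{OPW} studied the borderline Brownian environment. Those works do not address velocity increments or shocks.

We settle the question in favor of bifractality, in every dimension and for all $H\in(\frac12,2)$. The following statements hold uniformly in $t\ge1$, in the initial condition, and in a possible Fourier truncation of the force at wave numbers above $1/r$.

\begin{itemize}
\item[(i)] The inviscid velocity is a bounded function. Its \emph{positive} longitudinal increments over a distance $r$ are $O(r^h)$ in every $L^p$ (Theorem \ref{thm:semi} and Proposition \ref{prop:lip}).

\item[(ii)] For $r^h\le\xi\le\xi_0$, an increment exceeds $\xi$ in size with probability of order $r\,\xi^{-1/h}$ (Theorems \ref{thm:shock} and \ref{thm:tail}). For $H=1$ this is the integrated form of the power $4$ in \cite{CY2}.

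\item[(iii)] We have $\zeta_p=\min(ph,1)$ for all $p>0$. More precisely, $S_p$ is determined up to constants, and a logarithm appears exactly when $p=1/h$ (Theorem \ref{thm:mom}).

\item[(iv)] For $H<\frac54$ the energy spectrum, averaged over shells, is of order $k^{-1-2h}$. For $H=1$ this is the $k^{-5/3}$ law (Theorem \ref{thm:spec}).
\end{itemize}

Our approach has some features in common with the one of Hu, Huang, Nualart and Tindel \cite{HHNT}. They work with the noise integrated along a path, as in \eqref{FK}. This is a Gaussian variable whose variance can be read from the spectrum, even for a very rough noise. They estimate it through a dyadic decomposition, and they bound moments from below by confining the paths to a small ball. We use the same functional, and we produce shocks by confining the minimizing paths to two small balls.

A new difficulty is that a minimizing path depends on the noise. A union bound over its possible velocities would lose a logarithm, while logarithms are precisely what is at issue in \cite{MBPF}. We avoid the loss by showing that minimizers start near a $d$-dimensional subset of phase space which is determined by the past.

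Several ingredients come from elsewhere. The balance between kinetic energy and the supremum of the noise over a class of paths appears in \cite{DEP,OPW}. Frames moving with the large scale flow go back to Belinicher and L'vov \cite{BL}. Lemma \ref{lem:count} is a discrete form of Minty's parametrization of monotone sets \cite{Mi}. Proving semiconcavity by moving the end point of a minimizer is classical \cite{CS}.

The paper is arranged as follows. Section \ref{sec:prel} describes the noise and gives a chaining estimate. In Section \ref{sec:action} we construct the action and study it in moving frames. Section \ref{sec:semi} contains the one-sided H\"older bound, and Section \ref{sec:shock} shows that shocks form on every scale. Tails, moments and the spectrum are obtained in Section \ref{sec:mom}.

\smallskip
\paragraph{\textbf{Notations.}}
The positive constants $c,C$ may change from line to line. They depend only on $d$ and on the parameters $H,c_0,C_0$ of Hypothesis \ref{hyp}, and also on $p$ when a moment of order $p$ is involved. We write $X\asymp Y$ for $cY\le X\le CY$, and $\|\cdot\|_p$ for the norm of $L^p(\Omega)$. The letter $e$ denotes an arbitrary unit vector, and $e_1,\dots,e_d$ is the canonical basis. A dyadic number is an integer power of $2$. Once $t$ is fixed we omit it, and we set $\delta_zu(x)=u(x+z)-u(x)$. Finally $\PP=\bp\otimes\leb$ is the product probability on $\Omega\times\T^d$ and $\EE$ is its expectation, so that $S_p(z)=\EE|\delta_zu|^p$.

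\section{Preliminaries}\label{sec:prel}

We first specify the noise, and then record an estimate for Gaussian processes indexed by paths.

\subsection{Power-law noise}
Let $B_k$, $k\in\Z^d\setminus\{0\}$, be independent complex Brownian motions whose real and imaginary parts are independent and standard. We set
\[
W(t,x)=\re\sum_{k}A_k\,B_k(t)\,e^{2\pi\imath k\cdot x}.
\]
The following assumption is in force in the whole paper.

\begin{hypothesis}\label{hyp}
There exist $H\in(\frac12,2)$, $N\in[1,\infty]$ and $0<c_0\le C_0$ such that
\[
c_0|k|^{-H-d/2}\,\1_{\{|k|\le N\}}\le A_k\le C_0|k|^{-H-d/2}\qquad\text{for all }k\neq0.
\]
\end{hypothesis}

None of our constants depends on $N$. The lower bound on $A_k$ enters only through Section~\ref{sec:shock}.

\begin{example}
If $d=1$ and $A_k=|k|^{-H-1/2}$, the force has a spectrum proportional to $|k|^{1-2H}=|k|^{-3h}$. Thus all spectral exponents in $(-3,0)$ are covered. The model of \cite{CY1,CY2,MBPF} is $H=1$.
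\end{example}

\begin{example}
If $A_k=|k|^{-H-d/2}\1_{\{|k|\le N\}}$ with $N<\infty$, the force is smooth in space, as it is in simulations. Our two-sided bounds then hold at distances $r\ge1/N$.
\end{example}

We fix auxiliary exponents, depending only on $H$, such that
\begin{equation}\label{expo}
\tfrac12<b<b'<H\wedge1,\qquad 1-b<a<\tfrac12,\qquad (H-1)_+<\theta<1,\qquad 1+\theta<m<2,
\end{equation}
and we put
\begin{equation}\label{expo2}
\omega=\frac{1+a}{2-b}>1,\qquad \alpha=1-\frac1\omega\in(0,1).
\end{equation}

\subsection{Elements of Gaussian process theory}
A \emph{path} on a compact interval $J$ is an absolutely continuous map $\ga:J\to\R^d$ such that
\[
\|\ga\|_J:=\|\ga\|_\infty+|J|^{1/2}\|\dot\ga\|_{L^2(J)}<\infty.
\]
This norm is invariant under affine changes of time. We drop the index when $J=[0,1]$. A functional on paths is called \emph{continuous} if it is continuous for the uniform norm on each $\|\cdot\|_J$-bounded set. We shall use two classical facts.

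\smallskip
\noindent\emph{(i) Entropy bound.} Let $Y$ be a separable centered Gaussian process, let $D\ge\sup_i\|Y_i\|_2$, and let $\mathcal N(\epsilon)$ be the covering numbers of the index set for the distance $\|Y_i-Y_j\|_2$. Dudley's theorem and Gaussian concentration (see \cite{LT}) give, for $p\ge1$,
\[
\big\|\sup_i|Y_i|\big\|_p\le C\Big(D+\int_0^D\sqrt{\log\mathcal N(\epsilon)}\,d\epsilon\Big).
\]

\noindent\emph{(ii) Entropy of Sobolev balls.} For $0<\epsilon\le1$, the set $\{\|\ga\|_J\le1\}$ can be covered by $e^{C/\epsilon}$ balls of radius $\epsilon$ for the uniform norm \cite{BS}.

\begin{lemma}\label{lem:chain}
Let $0<\rho\le R$. Let $X$ be a continuous centered Gaussian process on $\{\|\ga\|_J\le2R\}$ such that $\|X(\ga)-X(\ga')\|_2\le\sigma\|\ga-\ga'\|_\infty^{b'}$. Then, for $p\ge1$,
\[
\Big\|\sup_{\mu,\zeta}|X(\mu+\zeta)-X(\mu)|\Big\|_p\le C\sigma\rho^{b'}\sqrt{\log(2R/\rho)},
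\]
where the supremum is over affine paths $\mu$ with $\|\mu\|_J\le R$ and paths $\zeta$ with $\|\zeta\|_J\le\rho$.
\end{lemma}

\begin{proof}
We apply (i) to $Y(\mu,\zeta)=X(\mu+\zeta)-X(\mu)$, with $D=\sigma\rho^{b'}$. The associated distance is at most $2\sigma(\|\mu-\mu'\|_\infty+\|\zeta-\zeta'\|_\infty)^{b'}$. By (ii), at uniform resolution $\epsilon\le\rho$ the logarithm of the covering number of the pairs $(\mu,\zeta)$ is at most $C\rho/\epsilon+C\log(2R/\epsilon)$. Hence the entropy integral is bounded by
\[
C\sigma\int_0^\rho\big(\rho/\epsilon+\log(2R/\epsilon)\big)^{1/2}\epsilon^{b'-1}d\epsilon,
\]
and the result follows because $b'>\frac12$.
\end{proof}

\section{Action functional}\label{sec:action}

In this section we define the inviscid solution by a variational formula. We then rescale the problem, remove the large scales of the force by a change of frame, and prove a regularity estimate for minimizers.

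\subsection{Construction of the action}
For a path $\ga$ on $J$ we set
\begin{equation}\label{defV}
V_J(\ga)=\int_JW(ds,\ga_s):=\sum_{j\ge0}X_j(\ga),\qquad
X_j(\ga)=\re\sum_{2^j\le|k|<2^{j+1}}A_k\int_Je^{2\pi\imath k\cdot\ga_s}\,dB_k(s).
\end{equation}
The integrands have bounded variation. The integrals are therefore Riemann--Stieltjes integrals, defined for all paths at once, and they agree with It\^o integrals when $\ga$ is adapted. An integration by parts shows that each $X_j$ is continuous.

\begin{proposition}\label{prop:V}
Fix $J$. Almost surely, the series \eqref{defV} converges uniformly on bounded sets, $V_J$ is continuous, and $\sup_\ga|V_J(\ga)|/(1+\|\ga\|_J)<\infty$.
\end{proposition}

\begin{proof}
The sum of the $A_k^2$ in the $j$-th block is at most $C2^{-2jH}$. Since $|e^{\imath x}-1|\le2|x|^{b'}$, we get
\[
\|X_j(0)\|_2\le C|J|^{1/2}2^{-jH},\qquad
\|X_j(\ga)-X_j(\ga')\|_2\le C|J|^{1/2}2^{-j(H-b')}\|\ga-\ga'\|_\infty^{b'}.
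\]
Lemma \ref{lem:chain} with $\rho=R\ge1$ yields $\be\sup_{\|\ga\|_J\le R}|X_j(\ga)|\le C|J|^{1/2}2^{-j(H-b')}R^{b'}$. After division by $R$, this is summable over $j\ge0$ and over dyadic $R\ge1$.
\end{proof}

\begin{definition}\label{def:sol}
The inviscid solution of \eqref{e1} with initial condition $\phi_0\in C(\T^d)$ is $u=\nabla\phi$, where
\begin{equation}\label{LO}
\phi(t,x)=\min_{\ga:\ \ga_t=x}\Big\{\phi_0(\ga_0)+\frac12\int_0^t|\dot\ga_s|^2ds+V_{[0,t]}(\ga)\Big\}.
\end{equation}
\end{definition}

Thanks to Proposition \ref{prop:V}, the direct method of the calculus of variations applies. For each $t>0$, almost surely, the minimum is attained for every $x$ and $\phi(t,\cdot)$ is continuous and periodic. Moreover, a sequence of minimizers with converging end points has a subsequence which converges uniformly to a minimizer. Since $V_J$ is additive in $J$, formula \eqref{LO} can be restarted from any fixed time in $[0,t)$. We shall see in Proposition \ref{prop:lip} that $\phi(t,\cdot)$ is Lipschitz.

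\begin{remark}
When finitely many $A_k$ are nonzero, \eqref{LO} is the usual Lax--Oleinik formula for the limit $\nu\downarrow0$ in \eqref{FK}; see \cite{EKMS,GIKP}. In general, the proof of Proposition \ref{prop:V} shows that $\phi(t,\cdot)$ is the uniform limit of the solutions driven by the modes $|k|<2^j$, as $j\to\infty$.
\end{remark}

\subsection{Rescaling and moving frames}\label{sec:frames}
Fix $t\ge1$, an integer $n\ge1$ and $\ep\in(0,1]$. Set $\ell=1/n$, $T=\ep^{2/3}\ell^{1-h}\le1$, and
\[
f(y)=T\ell^{-2}\phi(t-T,\ell y),\qquad \Phi(x)=T\ell^{-2}\phi(t,\ell x).
\]
Both functions are continuous and $n\Z^d$-periodic, and
\begin{equation}\label{velscale}
\nabla\Phi(x)=\ep^{2/3}\ell^{-h}u(t,\ell x).
\end{equation}
By \eqref{defh} we have $T^{3/2}\ell^{-2}=\ep\ell^{-H}$. Restarting \eqref{LO} at time $t-T$ and using Brownian scaling, we obtain
\begin{equation}\label{LO2}
\Phi(x)=\min_{\ga_1=x}\{f(\ga_0)+\ca(\ga)\},\qquad
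\ca(\ga)=\frac12\int_0^1|\dot\ga_s|^2ds+\ep\re\sum_q\sigma_q\int_0^1e^{2\pi\imath q\cdot\ga_s}d\beta_q(s).
\end{equation}
Here $q$ runs over $n^{-1}\Z^d\setminus\{0\}$, the series is summed in the blocks of \eqref{defV}, and $\sigma_q=n^HA_{nq}$. The $\beta_q$ are independent complex Brownian motions, independent of $f$. \emph{From now on we condition on $f$ and treat it as deterministic.} All our bounds will be uniform in $f$ and $n$, and those of this section are also uniform in $\ep$.

Hypothesis \ref{hyp} gives $\sum_{Q\le|q|<2Q}\sigma_q^2\le CQ^{-2H}$ for every $Q>0$. We sum over dyadic $Q$ and use $b'<H<1+\theta<2$. This yields, for $z\in\R^d$,
\begin{equation}\label{spec}
\sum_{|q|>1}\sigma_q^2|e^{2\pi\imath q\cdot z}-1|^2\le C|z|^{2b'},\qquad
\sum_{|q|\le1}\sigma_q^2|q|^2|e^{2\pi\imath q\cdot z}-1|^2\le C(|z|\wedge|z|^\theta)^2.
\end{equation}

When $H\ge1$, the force due to the modes $|q|\le1$ is not bounded uniformly in $n$, although its increments are. We therefore follow the trajectories of this force. For $w=(y,v)\in\R^{2d}$, let $\la^w$ be the adapted $C^1$ path which solves
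\begin{equation}\label{char}
d\dot\la^w_s=\ep\re\sum_{|q|\le1}2\pi\imath q\,\sigma_q\,e^{2\pi\imath q\cdot\la^w_s}\,d\beta_q(s),\qquad \la_0^w=y,\quad\dot\la_0^w=v.
\end{equation}
This equation has smooth Lipschitz coefficients and finitely many driving noises.

\begin{lemma}\label{lem:char}
The following holds for every $p\ge2$.

\smallskip
\noindent\emph{(i)} For $w=(y,v)$ and $w'=(y',v')$,
\[
\big\|\la_1^w-\la_1^{w'}-(y+v-y'-v')\big\|_p\le C\big(|w-w'|\wedge|w-w'|^\theta\big).
\]

\noindent\emph{(ii)} The field $w\mapsto\la_1^w$ has a continuous version, and $O_w:=\sup_{|v'-v|\le\sqrt d}|\la_1^{(y,v')}-\la_1^{(y,v)}|$ satisfies $\|O_w\|_p\le C$.

\smallskip
\noindent\emph{(iii)} Almost surely, for all $y\in\Z^d$ and $x\in\R^d$ there is $v\in\Z^d$ such that $|x-\la_1^{(y,v)}|\le O_{(y,v)}$.
\end{lemma}

\begin{proof}
Let $\Delta=\la^w-\la^{w'}$. By \eqref{spec}, $\dot\Delta_s-(v-v')$ is a martingale whose bracket has a density bounded by $C(|\Delta_s|\wedge|\Delta_s|^\theta)^2$. The Burkholder--Davis--Gundy inequality and Gronwall's lemma give $\|\sup_{s\le1}|\Delta_s|\|_p\le C|w-w'|$. Inserting this in the bracket, we get (i). Item (ii) follows from (i) by Kolmogorov's criterion.

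Fix $y\in\Z^d$. By (i), (ii) and the Borel--Cantelli lemma, almost surely
\[
|\la_1^{(y,v)}-\la_1^{(y,0)}-v|+O_{(y,v)}\le|v|^{(1+\theta)/2}
\]
for all but finitely many $v\in\Z^d$. Hence $\la_1^{(y,v)}-v=o(|v|)$ as $|v|\to\infty$ in $\R^d$. For every $x$, the continuous map $v\mapsto x+v-\la_1^{(y,v)}$ thus sends some large ball into itself. Brouwer's theorem provides $v'$ with $\la_1^{(y,v')}=x$, and we take for $v$ a lattice point nearest to $v'$.
\end{proof}

Set $\beta_q^w=\int_0^\cdot e^{2\pi\imath q\cdot\la_s^w}d\beta_q(s)$. By L\'evy's characterization, for each fixed $w$ the family $(\beta_q^w)_q$ has the same law as $(\beta_q)_q$. Only countably many values of $w$ will be used. For dyadic $\tau\le1$ let $J_\tau=[1-\tau,1]$, and define
\begin{equation}\label{defU}
U^w_\tau(\eta)=\re\sum_q\sigma_q\int_{J_\tau}\big(e^{2\pi\imath q\cdot\eta_s}-1-2\pi\imath q\cdot\eta_s\,\1_{\{|q|\le1\}}\big)\,d\beta_q^w(s).
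\end{equation}
The series converges as in Proposition \ref{prop:V}. We expand the kinetic energy of $\la^w+\eta$ and integrate the cross term by parts, using \eqref{char}. This shows that, almost surely, for all paths $\eta$ on $[0,1]$,
\begin{equation}\label{frame}
\ca(\la^w+\eta)=\ca(\la^w)+\dot\la_1^w\cdot\eta_1-v\cdot\eta_0+\ce^w(\eta),\qquad
\ce^w(\eta):=\frac12\int_0^1|\dot\eta_s|^2ds+\ep U^w_1(\eta).
\end{equation}
If $\eta$ and $\eta'$ agree outside $J_\tau$, then $U_1^w(\eta')-U_1^w(\eta)=U_\tau^w(\eta')-U_\tau^w(\eta)$.

\begin{lemma}\label{lem:M}
Let $M_w$ be the smallest number $M$ such that
\begin{equation}\label{Mbound}
|U^w_\tau(\mu+\zeta)-U^w_\tau(\mu)|\le M\tau^a\,\|\zeta\|_{J_\tau}^b\big(1+\|\mu\|_{J_\tau}+\|\zeta\|_{J_\tau}\big)^{m-b}
\end{equation}
for all dyadic $\tau\le1$, all affine paths $\mu$ and all paths $\zeta$. Then $\|M_w\|_p\le C$ for every $p\ge1$. In addition,
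\begin{equation}\label{Ugrowth}
|U_1^w(\eta)|\le M_w(1+\|\eta\|)^m.
\end{equation}
\end{lemma}

\begin{proof}
Let $R\ge1$, and let $\eta,\eta'$ be deterministic paths with values in the ball of radius $2R$. For $|q|\le1$, the integrand in \eqref{defU} has gradient $2\pi\imath q(e^{2\pi\imath q\cdot x}-1)$ at the point $x$. Hence \eqref{spec} gives
\[
\|U^w_\tau(\eta)-U^w_\tau(\eta')\|_2\le C\tau^{1/2}\big(\|\eta-\eta'\|_\infty^{b'}+R^\theta\|\eta-\eta'\|_\infty\big)
\le C\tau^{1/2}R^{1+\theta-b'}\|\eta-\eta'\|_\infty^{b'}.
\]
Take dyadic numbers $R\ge2$ and $\rho\le R$, and consider the pairs such that $\rho/2<\|\zeta\|_{J_\tau}\le\rho$ and $R/2\le1+\|\mu\|_{J_\tau}+\|\zeta\|_{J_\tau}<R$. By Lemma \ref{lem:chain}, the best constant in \eqref{Mbound} for these pairs has an $L^p$ norm bounded by
\[
C\tau^{1/2-a}\,(\rho/R)^{b'-b}\sqrt{\log(2R/\rho)}\;R^{1+\theta-m}.
\]
Owing to \eqref{expo}, this is summable over $\tau$, $\rho$ and $R$. The choice $\mu=0$, $\tau=1$ gives \eqref{Ugrowth}.
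\end{proof}

\subsection{Regularity of minimizers}
The exponent $\alpha$ in the next lemma is not optimal. We only need it to be positive, because the exponent $h$ will come from \eqref{velscale}.

\begin{lemma}\label{lem:reg}
Let $\ga$ be a minimizer in \eqref{LO2}, let $\eta=\ga-\la^w$, and suppose that $1+\|\eta\|\le R$. Assume that \eqref{Mbound} holds with a constant $M$ for all dyadic $\tau\le\frac12$, and set $\kappa=\ep MR^2$. Then there is $P\in\R^d$ such that
\begin{equation}\label{reg1}
\big|P-\dot\la_1^w-2(\eta_1-\eta_{1/2})\big|\le C\kappa^{1/(2-b)}
\end{equation}
and
\begin{equation}\label{reg2}
\Phi(\ga_1+z)\le\Phi(\ga_1)+P\cdot z+C(1+\kappa)^2|z|^{1+\alpha}\qquad\text{for }|z|\le1.
\end{equation}
\end{lemma}

\begin{proof}
For dyadic $\tau\le\frac12$, let $\mu$ be the chord of $\eta$ over $J_\tau$ and let $P_\tau$ be its slope. Set $\zeta=\eta-\mu$ and $\rho=\tau^{1/2}\|\dot\zeta\|_{L^2(J_\tau)}$. Then
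\[
\|\mu\|_{J_\tau}\le R,\qquad \|\zeta\|_\infty\le\rho,\qquad \|\zeta\|_{J_\tau}\le2\rho\le2R.
\]
By \eqref{frame}, $\eta$ minimizes $\ce^w$ among the paths with the same two end points. Replacing $\eta$ by $\mu$ on $J_\tau$ lowers the kinetic energy by $\rho^2/(2\tau)$. Therefore \eqref{Mbound} gives $\rho^2/(2\tau)\le C\kappa\tau^a\rho^b$, that is,
\begin{equation}\label{excess}
\rho\le C\kappa^{1/(2-b)}\tau^\omega.
\end{equation}
We have $|P_{\tau/2}-P_\tau|=2|\zeta_{1-\tau/2}|/\tau\le2\rho/\tau$. Since $\omega>1$, the slopes converge to a limit $P_0$, and
\[
|P_\tau-P_0|\le C\kappa^{1/(2-b)}\tau^{\omega-1}.
\]
We put $P=\dot\la_1^w+P_0$. The case $\tau=\frac12$ is \eqref{reg1}.

Given $0<|z|\le1$, choose the dyadic $\tau$ with $\tau\le\frac12|z|^{1/\omega}<2\tau$, and let $\eta'_s=\eta_s+z(s-1+\tau)_+/\tau$. Using $\la^w+\eta'$ as a competitor for $\Phi(\ga_1+z)$, we find
\[
\Phi(\ga_1+z)-\Phi(\ga_1)-P\cdot z\le(P_\tau-P_0)\cdot z+\frac{|z|^2}{2\tau}+\ep|U^w_\tau(\eta')-U^w_\tau(\mu)|+\ep|U^w_\tau(\eta)-U^w_\tau(\mu)|.
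\]
The first two terms on the right are at most $C(1+\kappa)\tau^{2\omega-1}$. By \eqref{Mbound} and \eqref{excess}, the last two are at most $C\kappa\tau^a(\rho+|z|)^b\le C(1+\kappa)^2\tau^{a+b\omega}$. Finally, \eqref{expo2} gives $a+b\omega=2\omega-1=\omega(1+\alpha)$, and \eqref{reg2} follows.
\end{proof}

\section{One-sided H\"older continuity}\label{sec:semi}

We now show that, on each scale $\ell$, the potential lies below its tangent planes up to an error of order $\ell^{1+h}$. It is essential that the moments of the constant in this estimate do not grow as $\ell\downarrow0$.

\begin{theorem}\label{thm:semi}
Let $t\ge1$ and $0<\ell\le1$. There is a measurable random function $\Lambda_\ell\ge1$ on $\T^d$, with $\EE\Lambda_\ell^p\le C$ for every $p\ge1$, such that almost surely the following holds. Whenever $|x'-x|\le\ell$, there exists $P\in\R^d$ with
\begin{equation}\label{semi}
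\phi(x'+z)\le\phi(x')+P\cdot z+\Lambda_\ell(x)\,\ell^{1+h}\Big(\frac{|z|}{\ell}\Big)^{1+\alpha}\qquad\text{for }|z|\le\ell.
\end{equation}
\end{theorem}

\begin{proof}
The statement for a scale in $[\ell,2\ell]$ implies the statement for $\ell$. We may therefore assume that $\ell=1/n$, and we use the setting of Section \ref{sec:frames} with $\ep=1$.

\smallskip
\noindent\textit{Step 1: Choice of a frame.}
Let $\ga$ be any minimizer in \eqref{LO2}. By Lemma \ref{lem:char}(iii), there is $w=(y,v)\in\Z^{2d}$ such that $\eta=\ga-\la^w$ satisfies $|\eta_0|\le\sqrt d$ and $|\eta_1|\le O_w$. We compare $\eta$ with its chord over $[0,1]$, whose norm is at most $\|\eta\|$. By \eqref{frame} and \eqref{Ugrowth},
\[
\|\dot\eta\|_{L^2}^2\le|\eta_1-\eta_0|^2+4M_w(1+\|\eta\|)^m.
\]
Since $\|\eta\|\le|\eta_0|+2\|\dot\eta\|_{L^2}$ and $m<2$, there is a constant $C_1\ge1$ such that
\begin{equation}\label{defK}
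1+\|\eta\|\le K_w:=C_1\big(1+O_w+M_w^{1/(2-m)}\big).
\end{equation}
Notice that $M_w\le K_w^{2-m}\le K_w$, and that $\|K_w\|_p\le C$ for all $p$, uniformly in $w$. Lemma \ref{lem:reg} now provides $P$ such that
\begin{equation}\label{semi2}
\Phi(\ga_1+z)\le\Phi(\ga_1)+P\cdot z+CK_w^6|z|^{1+\alpha}\qquad\text{for }|z|\le1.
\end{equation}

\noindent\textit{Step 2: Restriction on the frame.}
For $R\ge1$, let $\Gamma_R$ be the set of those $(y,v)\in\Z^{2d}$ for which there is $y'$ with $|y'-y|\le\sqrt d$ and
\begin{equation}\label{Gamma}
f(y'+z)\ge f(y')+v\cdot z-|z|^2-R^2\qquad\text{for all }z\in\R^d.
\end{equation}
This set increases with $R$ and depends only on $f$.

We move the starting point of $\ga$, by setting $\eta'_s=\eta_s+(1-s)z$. From \eqref{Ugrowth}, \eqref{defK} and Young's inequality we get
\[
\ce^w(\eta)\ge-K_w^2,\qquad
\ce^w(\eta')\le\tfrac12(K_w+|z|)^2+K_w^{2-m}(K_w+2|z|)^m\le|z|^2+CK_w^2.
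\]
On the other hand, \eqref{frame} and the minimality of $\ga$ give
\[
f(\ga_0+z)-v\cdot z+\ce^w(\eta')\ge f(\ga_0)+\ce^w(\eta).
\]
Hence $w\in\Gamma_{C_2K_w}$ for a constant $C_2\ge1$, with $y'=\ga_0$. A point $w\in\Z^{2d}$ with this property will be called \emph{active}.

\smallskip
\noindent\textit{Step 3: Conclusion.}
Define
\[
K(x)=\sup\big\{K_w:\ w\text{ is active and }|x-\la_1^w|\le2K_w\big\}.
\]
Let $|x'-x|\le1$, and apply the first two steps to a minimizer ending at $x'$. The resulting $w$ is active and $|x-\la_1^w|\le1+O_w\le2K_w$. Thus \eqref{semi2} holds at $x'$ with $K(x)$ in place of $K_w$. In the original variables, this is \eqref{semi} with $\Lambda_\ell(x)=CK(x/\ell)^6$.

Translating $y$ by a vector of $n\Z^d$ translates $\la^w$ by the same vector. It changes neither $K_w$ nor the property of being active. So $K$ is periodic, and bounding the supremum by a sum we obtain
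\[
\int_{[0,n)^d}K(x)^pdx\le C\sum_{w:\ y\in[0,n)^d}K_w^{p+d}\,\1_{\{w\text{ active}\}}.
\]
We split according to the dyadic $R\ge1$ for which $R/2<K_w\le R$. The sets $\Gamma_R$ are deterministic, so Lemma \ref{lem:count} below yields
\[
\be\int_{[0,n)^d}K(x)^pdx\le Cn^d\sum_{R}R^{p+4d}\,\sup_w\bp(K_w>R/2)\le Cn^d.
\]
As $p$ is arbitrary, the moment bounds on $\Lambda_\ell$ follow.
\end{proof}

It remains to prove the counting estimate used in Step 3.

\begin{lemma}\label{lem:count}
Let $f$ be any $n\Z^d$-periodic function and let $R\ge1$. Then $\Gamma_R$ contains at most $Cn^dR^{3d}$ points $(y,v)$ with $y\in[0,n)^d$.
\end{lemma}

\begin{proof}
Taking $z=\pm ne_i$ in \eqref{Gamma}, we see that $|v\cdot e_i|\le n+R^2/n\le2nR^2$. Hence the vector $v+3y\in\Z^d$ takes at most $C(nR^2)^d$ values.

Suppose that two points $(y_1,v_1)$ and $(y_2,v_2)$ of $\Gamma_R$ give the same value. Let $y_1',y_2'$ be as in \eqref{Gamma}, and put $z=y_2'-y_1'$. Adding the inequality \eqref{Gamma} from $y_1'$ to $y_2'$ and the one from $y_2'$ to $y_1'$, we get
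\[
3(y_2-y_1)\cdot z=(v_1-v_2)\cdot z\le2|z|^2+2R^2.
\]
Since $|y_2-y_1-z|\le2\sqrt d$, this implies $|z|^2\le6\sqrt d\,|z|+2R^2$, and so $|y_2-y_1|\le CR$. Each value is therefore taken at most $CR^d$ times.
\end{proof}

In terms of the velocity, Theorem \ref{thm:semi} reads as follows.

\begin{proposition}\label{prop:lip}
Let $t\ge1$. Almost surely $\phi(t,\cdot)$ is Lipschitz, and $\be\|u\|_{L^\infty}^p\le C$ for every $p$. If $x'$ and $x''=x'+\rho e$ are points of differentiability within distance $\ell$ of $x$, and $0\le\rho\le\ell$, then
\begin{equation}\label{oneside}
e\cdot\big(u(x'')-u(x')\big)\le2\Lambda_\ell(x)\,\ell^h(\rho/\ell)^\alpha.
\end{equation}
In particular, $\EE(e\cdot\delta_{re}u)_+^p\le Cr^{ph}$ for all $p>0$ and $0<r\le1$.
\end{proposition}

\begin{proof}
Every $x'$ is within distance $1$ of a point $x$ such that $\Lambda_1(x)\le\Lambda_*:=C\int_{\T^d}\Lambda_1$. Taking $\ell=1$ and $z=\pm e_i$ in \eqref{semi}, we get $|P|\le\sqrt d\,\Lambda_*$ by periodicity. Thus $\phi(x'+z)-\phi(x')\le C\Lambda_*|z|$ for all $x'$ and $|z|\le1$, which proves the first assertion.

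At a point of differentiability, \eqref{semi} forces $P=u(x')$. We obtain \eqref{oneside} by adding the inequality \eqref{semi} from $x'$ to $x''$ and the one from $x''$ to $x'$. The last assertion is the case $\ell=\rho=r$, $x'=x$.
\end{proof}

\section{Formation of shocks}\label{sec:shock}

This section gives the lower bound on the tail of the increments. We show that a region of size $\ell$ contains a shock of strength $\ell^h$ with a probability which is bounded below uniformly in $\ell$. On the event that we construct, every minimizer ending in the region passes through one of two small balls.

\begin{theorem}\label{thm:shock}
There are constants $c,\xi_0\in(0,1)$ such that, for all $t\ge1$, all $r>0$ with $r\ge1/N$, and all $\xi\in[r^h,\xi_0]$,
\[
\PP\big(e\cdot\delta_{re}u<-\xi\big)\ge c\,r\,\xi^{-1/h}.
\]
\end{theorem}

\begin{proof}
We use the setting of Section \ref{sec:frames}. We shall choose constants $q_0$, $M_0$, $R_0$, $\ep$ and $\rho_0$, in this order, and work with integers $n$ such that
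\begin{equation}\label{ncond}
R_0+2\le n\le N/q_0.
\end{equation}

\noindent\textit{Step 1: A potential with two wells.}
Fix a smooth radial function $0\le\psi\le1$, supported in $B(0,\frac14)$, with $\psi(0)=1$. Fix a smooth function $\chi$ on $[0,\frac12]$ with $\chi=0$ on $[0,\frac14]$ and $\chi(\frac12)=1$. Set
\[
G(x)=-50\big[\psi(x-e)+\psi(x+e)\big],\qquad
g(s,x)=\chi'(s)G(x)+\tfrac12\chi(s)^2|\nabla G(x)|^2\quad\text{for }s\le\tfrac12,
\]
and $g(s,x)=0$ for $s>\frac12$. Differentiating $\chi(s)G(\eta_s)$, we see that for every path $\eta$,
\begin{equation}\label{square}
\int_0^{1/2}\big(\tfrac12|\dot\eta_s|^2+g(s,\eta_s)\big)ds=\tfrac12D^2+G(\eta_{1/2}),\qquad
D^2:=\int_0^{1/2}\big|\dot\eta_s-\chi(s)\nabla G(\eta_s)\big|^2ds.
\end{equation}

Let $\hat g(s,q)=\int g(s,x)e^{-2\pi\imath q\cdot x}dx$. This function is real because $g$ is even in $x$, and $|\hat g(s,q)|\le C(1+|q|)^{-d-1}$. The periodization of $g$ is
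\[
g_n(s,x)=\sum_{k\in\Z^d}g(s,x+nk)=n^{-d}\sum_{q\in n^{-1}\Z^d}\hat g(s,q)\cos(2\pi q\cdot x).
\]
We choose $q_0\ge1$ such that $n^{-d}\sum_{|q|>q_0}|\hat g(s,q)|\le1$ for all $s$ and $n$.

\smallskip
\noindent\textit{Step 2: The favorable event.}
Let $w=(y,v)$ be a point of $\R^{2d}$ such that
\begin{equation}\label{contact}
f_w(z):=f(y+z)-f(y)-v\cdot z\ge-\tfrac18|z|^2\qquad\text{for all }z\in\R^d.
\end{equation}
Such points will be provided in Step 5. Put $k_q(s)=n^{-d}\hat g(s,q)/(\ep\sigma_q)$ for $0<|q|\le q_0$, and $k_q=0$ otherwise. By \eqref{ncond} and Hypothesis \ref{hyp}, $\sigma_q^2\ge c_0^2\,n^{-d}q_0^{-2H-d}$ for $0<|q|\le q_0$. Hence
\[
\sum_q\int_0^1k_q(s)^2ds\le C\ep^{-2}.
\]
Let $\bar U_\tau$ and $\bar M$ be defined like $U_\tau^w$ and $M_w$, with $\beta_q^w-\int_0^\cdot k_q(s)ds$ in place of $\beta_q^w$. By Lemma \ref{lem:M}, we can choose $M_0$, independent of $\ep$, $n$ and $w$, such that $\bp(M_w\le M_0)\ge\frac12$. We define $\cg_w=\{\bar M\le M_0\}$. The Cameron--Martin theorem and the Cauchy--Schwarz inequality give
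\begin{equation}\label{CM}
\bp(\cg_w)\ge\frac14\exp\Big(-\sum_q\int_0^1k_q(s)^2ds\Big)\ge p_0:=\frac14e^{-C\ep^{-2}}.
\end{equation}

Since $g$ vanishes after time $\frac12$, we have $U^w_\tau=\bar U_\tau$ for $\tau\le\frac12$. Since the $k_q$ are real, we also have
\[
\ep U_1^w(\eta)=\ep\bar U_1(\eta)+\int_0^1n^{-d}\sum_{0<|q|\le q_0}\hat g(s,q)\big(\cos(2\pi q\cdot\eta_s)-1\big)ds.
\]
We insert this in \eqref{frame} and discard the terms that are constant when $\eta_1$ is fixed. On $\cg_w$, the path $\la^w+\eta$ is thus a minimizer for $\Phi(\la_1^w+x)$ if and only if $\eta$ minimizes, subject to $\eta_1=x$, a functional
\begin{equation}\label{defI}
I(\eta)=f_w(\eta_0)+\int_0^1\big(\tfrac12|\dot\eta_s|^2+g_n(s,\eta_s)\big)ds+\mathcal R(\eta),\qquad
|\mathcal R(\eta)|\le1+\ep M_0(1+\|\eta\|)^m.
\end{equation}

\noindent\textit{Step 3: Confinement of the minimizers.}
In this step and the next we work on $\cg_w$. Let $|x|\le4$ and let $\eta$ minimize $I$ with $\eta_1=x$. Our two competitors are the piecewise affine paths which take the values $0,\pm e,\pm e,x$ at the times $0,\frac14,\frac12,1$.

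Assume that $\ep M_0\le1$. The competitors then satisfy $I\le C$, whereas \eqref{contact} gives
\[
I(\eta)\ge-\tfrac18\big(4+\|\dot\eta\|_{L^2}\big)^2+\tfrac12\|\dot\eta\|_{L^2}^2-C-\big(5+2\|\dot\eta\|_{L^2}\big)^m.
\]
So there is $R_0$, independent of $\ep$ and $n$, such that $1+\|\cdot\|\le R_0$ for $\eta$ and for both competitors. We now fix $\ep$ so small that $\kappa=\ep M_0R_0^2\le1$ and that the right-hand side of \eqref{reg1} is at most $\frac14$. For the three paths we then have $|\mathcal R|\le2$. Moreover $g_n=g$ along them, by \eqref{ncond}.

We have $G(\pm e)=-50$ and $\nabla G(\pm e)=0$. Hence \eqref{square}, applied to the competitors, gives
\begin{equation}\label{Iup}
I(\eta)\le2-50+\min_\pm|x\mp e|^2+2.
\end{equation}
Next we apply \eqref{square} to $\eta$ itself. As long as $\eta$ has not entered the closed ball of radius $2$, we have $\nabla G(\eta_s)=0$. It follows that $|\eta_0|\le\max(2,|\eta_{1/2}|)+D$, and \eqref{contact} gives $f_w(\eta_0)\ge-\max(1,\frac14|\eta_{1/2}|^2)-\frac14D^2$. The kinetic energy of $\eta$ on $[\frac12,1]$ is at least $|x-\eta_{1/2}|^2$. Comparing with \eqref{Iup}, we obtain
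\begin{equation}\label{key}
G(\eta_{1/2})-\max\big(1,\tfrac14|\eta_{1/2}|^2\big)+|x-\eta_{1/2}|^2\le-44+\min_\pm|x\mp e|^2.
\end{equation}
Since $|x-\eta_{1/2}|^2\ge\frac12|\eta_{1/2}|^2-16$, the left-hand side is at least $G(\eta_{1/2})-17$. The right-hand side is at most $-19$. Thus $G(\eta_{1/2})<0$, which means that
\[
|\eta_{1/2}-e|\le\tfrac14\qquad\text{or}\qquad|\eta_{1/2}+e|\le\tfrac14.
\]
We say that $\eta$ is of type $+$ in the first case and of type $-$ in the second.

As $G\ge-50$, inequality \eqref{key} now reduces to $|x-\eta_{1/2}|^2\le7+\min_\pm|x\mp e|^2$. Take $x=x_\perp+3e$, where $x_\perp\cdot e=0$ and $|x_\perp|\le1$. Then $|x-\eta_{1/2}|^2\le12<(15/4)^2$, so $\eta$ must be of type $+$. In the same way, minimizers ending at $x_\perp-3e$ are of type $-$.

\smallskip
\noindent\textit{Step 4: The jump of the velocity.}
Fix $x_\perp$ as above, and consider the segment from $x_\perp-3e$ to $x_\perp+3e$. The points which admit a minimizer of type $+$ form a nonempty closed subset of it, and so do those which admit one of type $-$. These two sets cover the segment, so they have a common point $x_*$.

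We apply Lemma \ref{lem:reg}, with $M=M_0$ and $R=R_0$, to a minimizer of each type ending at $x_*$. Let $P^+$ and $P^-$ be the resulting vectors. By \eqref{reg1},
\[
e\cdot(P^--P^+)\ge2\cdot\tfrac32-\tfrac12=\tfrac52.
\]
The same lemma shows that \eqref{reg2} holds, with a fixed constant $C_3$ in front of $|z|^{1+\alpha}$, at every point of $B(\la_1^w,4)$. Choose $\rho_0\le\frac12$ with $4C_3\rho_0^\alpha\le\frac12$, and let $0<\rho\le\rho_0$. For $0<\rho'<\rho$, put $x'=\la_1^w+x_*-\rho'e$ and $x''=x'+\rho e$. Both points belong to $B(\la_1^w,4)$. If $\Phi$ is differentiable at them, the argument for \eqref{oneside} gives
\[
e\cdot\big(P^--\nabla\Phi(x')\big)\le2C_3\rho^\alpha,\qquad e\cdot\big(\nabla\Phi(x'')-P^+\big)\le2C_3\rho^\alpha.
\]
Adding these inequalities, we find that $x'$ belongs to the periodic set
\[
\cs=\big\{x:\ e\cdot\big(\nabla\Phi(x+\rho e)-\nabla\Phi(x)\big)\le-2\big\}.
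\]
The function $\Phi$ is differentiable almost everywhere. Integrating over $\rho'$, and over $x_\perp$ if $d\ge2$, we conclude that
\begin{equation}\label{local}
\leb\big(\cs\cap B(\la_1^w,4)\big)\ge c\rho\qquad\text{on }\cg_w.
\end{equation}

\noindent\textit{Step 5: Summation over frames.}
For $j\in\Z^d$, let $y_j$ minimize $f(y)+\frac18|y-j|^2$. We make the choice periodic, so that $y_{j+nk}=y_j+nk$. Put $v_j=\frac14(j-y_j)$ and $w_j=(y_j,v_j)$. Then $w_j$ satisfies \eqref{contact}.

The minimality of $y_i$ and $y_j$ implies $(y_j-y_i)\cdot(j-i)\ge0$. Since $y_j+v_j=\frac34y_j+\frac14j$, we deduce that
\[
|y_j+v_j-y_i-v_i|\ge c\big(|w_j-w_i|+|j-i|\big).
\]
Together with Lemma \ref{lem:char}(i) and Markov's inequality, this gives, for every $p\ge2$,
\[
\bp\big(|\la_1^{w_j}-\la_1^{w_i}|\le8\big)\le C(1+|j-i|)^{-(1-\theta)p}.
\]
Hence $L_j=\#\{i\in\Z^d:|\la_1^{w_j}-\la_1^{w_i}|\le8\}$ satisfies $\be L_j\le C$. Fix a constant $L$ such that $\bp(L_j>L)\le p_0/2$, and call $j$ \emph{good} if $\cg_{w_j}$ occurs and $L_j\le L$. By \eqref{CM}, each $j$ is good with probability at least $p_0/2$.

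No point of $\R^d$ lies in more than $L$ of the balls $B(\la_1^{w_j},4)$ with $j$ good. By periodicity and \eqref{local},
\[
L\,\leb\big(\cs\cap[0,n)^d\big)\ge\sum_{j\in[0,n)^d,\ j\text{ good}}\leb\big(\cs\cap B(\la_1^{w_j},4)\big)\ge c\rho\,\#\{j\in[0,n)^d:\ j\text{ good}\}.
\]
We take expectations and return to the original variables through \eqref{velscale}, with $r=\rho\ell$. This yields
\begin{equation}\label{lowell}
\PP\big(e\cdot\delta_{re}u\le-2\ell^h\big)\ge c\,r/\ell
\end{equation}
whenever $\ell=1/n$, condition \eqref{ncond} holds and $r\le\rho_0\ell$.

\smallskip
\noindent\textit{Step 6: Conclusion.}
Let $C_4=\max(q_0,1/\rho_0)$ and $n=\lfloor1/(C_4\xi^{1/h})\rfloor$. If $\xi_0$ is small enough, then $n\ge R_0+2$ and
\[
C_4r\le C_4\xi^{1/h}\le\ell\le2C_4\xi^{1/h}.
\]
It follows that $r\le\rho_0\ell$, that $n\le1/(q_0r)\le N/q_0$, and that $2\ell^h>\xi$. The theorem is now a consequence of \eqref{lowell}.
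\end{proof}

\section{Moment estimates}\label{sec:mom}

We first prove the upper bound which matches Theorem \ref{thm:shock}. The reason behind it is that increments have zero spatial mean, so large drops of the velocity must be compensated by rises, and these are limited by \eqref{oneside}.

\begin{theorem}\label{thm:tail}
Let $t\ge1$, $0<r\le1/(3\sqrt d)$ and $0<\xi\le1$. There is a random variable $\Theta$, with $\|\Theta\|_p\le C$ for every $p\ge1$, such that
\[
\leb\{x\in\T^d:\ |\delta_{re}u(x)|>\xi\}\le\Theta\,r\,\xi^{-1/h}.
\]
In particular, $\PP(|\delta_{re}u|>\xi)\le Cr\,\xi^{-1/h}$.
\end{theorem}

\begin{proof}
We treat longitudinal increments first.

\smallskip
\noindent\textit{Step 1.} We claim that for all $\rho>0$, all $0<\ell\le1$ and every unit vector $e'$,
\begin{equation}\label{long}
\leb\{x\in\T^d:\ e'\cdot\delta_{\rho e'}u(x)\le-\ell^h\}\le C\,\frac\rho\ell\int_{\T^d}\Lambda_\ell^{1/\alpha}dx.
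\end{equation}
We may assume that $\rho\le\ell$. Let $n=\lfloor\ell/\rho\rfloor$ and $u_j(x)=e'\cdot u(x+j\rho e')$ for $0\le j\le n$. These quantities are defined for almost every $x$. Let $D(x)$ be the number of $j<n$ such that $u_{j+1}(x)-u_j(x)\le-\ell^h$.

Once these $D$ steps are removed, at most $D+1$ stretches remain, and their total length is at most $\ell$. We apply \eqref{oneside} to each stretch. By concavity of the power $\alpha$,
\[
u_n-u_0\le-D\ell^h+2\Lambda_\ell\,\ell^h(D+1)^{1-\alpha}.
\]
The left-hand side has zero integral over $\T^d$. Put $X=1+\int D\,dx$ and $Y=\int\Lambda_\ell^{1/\alpha}dx\ge1$. H\"older's inequality gives $X\le1+2Y^\alpha X^{1-\alpha}\le3Y^\alpha X^{1-\alpha}$, so that $X\le3^{1/\alpha}Y$. By translation invariance, $\int D\,dx$ is $n$ times the left-hand side of \eqref{long}. Since $n\ge\ell/(2\rho)$, the claim follows.

\smallskip
\noindent\textit{Step 2.} Let $\rho=2\sqrt d\,r$, $\ell'=3\sqrt d\,r$, and $z=\rho e'$ with $e'\in\{\pm e_1,\dots,\pm e_d\}$. We add the inequalities \eqref{semi}, at the scale $\ell'$, from $x$ to $x+re$, from $x+re$ to $x+z$, and from $x+z$ to $x$. For almost every $x$, this gives
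\[
-\delta_{re}u(x)\cdot(z-re)\le-z\cdot\delta_zu(x)+C\Lambda_{\ell'}(x)r^{1+h}.
\]
For at least one choice of $e'$ we have $-\delta_{re}u(x)\cdot z\ge2r|\delta_{re}u(x)|$. Therefore
\[
|\delta_{re}u(x)|\le C\Lambda_{\ell'}(x)r^h+2\sqrt d\,\max_{e'}\big(e'\cdot\delta_{\rho e'}u(x)\big)_-.
\]
By Markov's inequality, the first term exceeds $\xi/2$ on a set of measure at most $Cr\xi^{-1/h}\int\Lambda_{\ell'}^{1/h}dx$. For the second term we use \eqref{long} with $\ell^h=\xi/(4\sqrt d)$. The theorem follows with $\Theta=C\int(\Lambda_{\ell'}^{1/h}+\Lambda_\ell^{1/\alpha})dx$.
\end{proof}

We can now determine the structure functions of all orders.

\begin{theorem}\label{thm:mom}
Assume Hypothesis \ref{hyp}, and let $u$ be the inviscid solution with any initial condition $\phi_0\in C(\T^d)$. There is a constant $r_0>0$ such that, for all $p>0$, all $t\ge1$, all unit vectors $e$ and all $r\in(0,r_0]$ with $r\ge1/N$,
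\begin{equation}\label{main}
S_p(re)\asymp\EE(e\cdot\delta_{re}u)_-^p\asymp
\begin{cases}
r^{ph}&\text{if }p<1/h,\\
r\log(1/r)&\text{if }p=1/h,\\
r&\text{if }p>1/h.
\end{cases}
\end{equation}
The implied constants depend only on $p,d,H,c_0,C_0$, and the upper bounds in terms of $r$ hold for all $0<r\le1/(3\sqrt d)$. In particular, if $N=\infty$, then
\[
\zeta_p=\min\Big(\frac{2H-1}{3}\,p,\ 1\Big)\qquad\text{for all }p>0.
\]
\end{theorem}

\begin{proof}
We begin with the upper bound. By Theorem \ref{thm:tail} with $\xi=1$ and Proposition \ref{prop:lip},
\[
\EE\big[|\delta_{re}u|^p\1_{\{|\delta_{re}u|>1\}}\big]\le r\,\be\big[(2\|u\|_{L^\infty})^p\,\Theta\big]\le Cr.
\]
Using Theorem \ref{thm:tail} for $r^h\le\xi\le1$, we deduce that
\[
S_p(re)\le r^{ph}+Cr\int_{r^h}^1\xi^{p-1-1/h}d\xi+Cr.
\]
For the lower bound, choose $r_0\le1/(3\sqrt d)$ such that $r_0^h\le\xi_0/2$. Theorem \ref{thm:shock} gives
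\[
S_p(re)\ge\EE(e\cdot\delta_{re}u)_-^p\ge cr\int_{r^h}^{\xi_0}\xi^{p-1-1/h}d\xi.
\]
In each of the three cases, both expressions have the order stated in \eqref{main}.
\end{proof}

The energy spectrum follows from the case $p=2$, by the argument used for smooth forces in \cite{Bo1,BoK}. Let $\hat u(t,k)$, $k\in\Z^d$, be the Fourier coefficients of the velocity.

\begin{theorem}\label{thm:spec}
Suppose that $H<\frac54$. There is a constant $L>1$ such that, for all $t\ge1$ and all finite $Q$ with $1/r_0\le Q\le N$,
\[
\frac1Q\sum_{Q/L\le|k|\le LQ}\be|\hat u(t,k)|^2\asymp Q^{-1-2h}.
\]
For $H=1$ the right-hand side is $Q^{-5/3}$.
\end{theorem}

\begin{proof}
The assumption means that $2<1/h$. Parseval's identity reads
\[
S_2(re_i)=4\sum_k\sin^2(\pi rk_i)\,\be|\hat u(t,k)|^2.
\]
For $Q'\ge1$, we take $r=1/(6\sqrt d\,Q')$ and sum over $i$. The upper bound in \eqref{main} gives
\[
\sum_{Q'\le|k|<2Q'}\be|\hat u(t,k)|^2\le CQ'^{-2h},
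\]
which proves the upper bound of the theorem.

Now take $r=1/Q$. By the last estimate, the modes with $|k|<Q/L$ contribute at most $CQ^{-2}(Q/L)^{2-2h}$ to $S_2(re_1)$. The modes with $|k|>LQ$ contribute at most $C(LQ)^{-2h}$. Since $S_2(re_1)\ge cQ^{-2h}$, the lower bound follows when $L$ is large enough.
\end{proof}

\begin{remark}
The estimates are uniform in $\phi_0$. They therefore hold for random initial conditions independent of the noise, and in particular for every stationary solution.
\end{remark}

\begin{remark}
For the force of \cite{CY1,CY2,MBPF}, Theorem \ref{thm:mom} gives $S_3(re)\asymp r\log(1/r)$, and a pure power, up to constants, for every $p\ne3$. Any curvature of $\zeta_p$ measured in this model is therefore an effect of the finite range of scales.
\end{remark}

\begin{remark}
The limit $\nu\downarrow0$ is taken first throughout the paper, and we do not determine the dissipation scale at positive viscosity. The end points $H=\frac12$ and $H=2$ are not covered, since the exponents \eqref{expo} cannot be chosen there.
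\end{remark}

\end{document}
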